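\documentclass[envcountsame]{llncs}
\usepackage{amsmath,amssymb}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Digit}{Digit}
\DeclareMathOperator{\Test}{Test}

\title{The Frobenius Problem in Fixed Dimension Revisited}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\begin{document}
\maketitle

\begin{abstract}
We consider the computation of the Frobenius number of $n$ positive integers of total bit length $L$. Kannan's algorithm of 1992 is polynomial for every fixed $n$, but the degree of the polynomial is bounded only by $n^{O(n)}$. We show that the degree must grow exponentially with $n$. The problem is W[1]-hard for the parameter $n$, and under the Exponential Time Hypothesis it cannot be solved in time $f(n)\,L^{O(2^{n/65})}$ for any computable $f$. We nearly match this bound by a deterministic algorithm of degree $2^{O(n\log\log n)}$. The hardness proof uses constraints of the form produced by weak Cooper elimination, which trades case distinctions for bounded variables and divisibility constraints.
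\end{abstract}

\section{Introduction}

The Frobenius problem asks for the largest amount that cannot be paid with coins of given values $a_1,\ldots,a_n$. It goes back to the nineteenth century~\cite{RA05}, and its complexity has been studied along two lines: (i)~hardness when $n$ is part of the input, where Ram\'irez Alfons\'in proved NP-hardness under Turing reductions~\cite{RA96} and Matsubara announced $\Sigma_2^p$-completeness~\cite{Mat16}; (ii)~polynomial algorithms for fixed $n$, due to Kannan~\cite{Kan92} and to Barvinok and Woods~\cite{BW03}, together with their extensions to $\forall\exists$ integer programs~\cite{Kan92,ES08}. We are interested in how the running time depends on $n$ when the coins are written in binary with total length $L$. The reductions of the first line use a number of coins that grows with the instance. The algorithms of the second line have a degree that grows with $n$, and Kannan's analysis bounds it by $n^{O(n)}$.

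Whether one given amount can be paid is an integer program in $n$ variables. It can be decided in time $f(n)L^{O(1)}$~\cite{Len83,Kan87}, so it is fixed-parameter tractable. For 4-block integer programs, a parameter-dependent degree has recently been removed as well~\cite{JOW26,KLL26}. To our knowledge, it has been open whether the same is possible for the Frobenius number.

The closest earlier results do not answer this question. Bach, Eisenbrand, Rothvoss, and Weismantel~\cite{BERW25} decide $\forall\exists$ statements with a fixed number of equations in pseudopolynomial time, which is exponential in $L$. Kowalik et al.~\cite{KLMPS24} prove a doubly exponential lower bound for membership in the integer cone of a polytope, which is a different problem. Nguyen and Pak~\cite{NP17a,NP17b} obtain NP-hardness in fixed dimension, but they need three quantifier blocks, and the Frobenius problem has two.

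Our contribution is a negative answer, together with nearly matching bounds on the degree. The Frobenius problem is W[1]-hard for the parameter $n$, and it is NP-hard already for $O(\log L)$ coins. Under the Exponential Time Hypothesis (ETH), the degree is at least $2^{\Omega(n)}$, however large the factor $f(n)$ may be (Theorem~\ref{thm:lower}). In the other direction, we lower the degree from $2^{O(n\log n)}$ to $2^{O(n\log\log n)}$ (Theorem~\ref{thm:upper}).

The form of the constraints in our hardness proof comes from the \emph{weak Cooper elimination} of Bromberger, Sturm, and Weidenbach~\cite{BSW15}, which builds on the resolvents of Jovanovi\'c and de Moura~\cite{JdM13}. Where Cooper's procedure~\cite{Coo72} produces a large disjunction, weak Cooper elimination produces one conjunction with additional bounded, or \emph{guarded}, variables and divisibility constraints. Its authors use it to make a solver terminate. We use constraints of this form for compression. A few guarded variables can stand for exponentially many cases, and we show that each of them costs only two coins. For the algorithm, we write an unknown vector as an anchor near its lower bounds plus an offset from a small set. This turns the absence of solutions into a conjunction.

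Several other ingredients are borrowed. Storing data in the residues of a continued fraction is the idea of Nguyen and Pak~\cite{NP17b}. Aggregation of equations is classical, see~\cite{Kan83}. Our algorithm follows Kannan~\cite{Kan92} in splitting the parameter space into regions with a common branching rule. It branches on projections as proposed by Dadush~\cite{Dad12}, and it relies on the subspace flatness theorem of Reis and Rothvoss~\cite{RR23}.

Section~\ref{sec:mot} fixes notation and illustrates three obstacles to a hardness proof. Section~\ref{sec:coins} translates guarded $\forall\exists$ sentences into coins. Section~\ref{sec:cases} builds small guarded problems for large case distinctions. Section~\ref{sec:branch} develops the branching rule for the algorithm, and Section~\ref{sec:main} proves both bounds. We close with the remaining gap.

\section{Motivation}\label{sec:mot}

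We write $\N=\{0,1,\ldots\}$ and $[l,u]=\{x\in\Z: l\le x\le u\}$. Logarithms are binary, and vectors are compared componentwise. The letter $f$ denotes a nondecreasing computable function, which may change between occurrences. Constants hidden by $O(\cdot)$ are absolute.

A \emph{coin system} is a vector $a$ of $n\ge2$ positive integers with greatest common divisor $1$. An integer $t$ is \emph{representable} if $t=a\cdot x$ for some $x\in\N^n$. The \emph{Frobenius number} $g(a)$ is the largest integer that is not representable. The decision problem \textsc{Frobenius} asks, for given $a$ and $\tau$, whether $g(a)\ge\tau$.

ETH states that for some $\varepsilon>0$, 3-SAT with $v$ variables cannot be solved in time $O(2^{\varepsilon v})$. \textsc{Clique} asks whether a graph with $V$ vertices has $k$ pairwise adjacent vertices. It is NP-hard, and it is W[1]-hard for the parameter $k$~\cite{DF95}. Under ETH it cannot be solved in time $f(k)V^{o(k)}$~\cite{CHKX06}.

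A \emph{problem} is a conjunction of linear equations, inequalities, and divisibility constraints $d\mid p$ over integer variables. All coefficients are integers, $d$ is a positive constant, and $p$ is a linear polynomial. A problem is \emph{guarded} if every variable $x$ has \emph{guards} $0\le x\le u_x$ with a constant $u_x\in\N$. Its \emph{weight} is the number of its variables, inequalities, and divisibility constraints. Guards and equations are not counted.

Consider the formula $\exists x: p\le 5x\wedge x\le q$. Cooper's procedure tries the five possible values of the least slack $5x-p$, one disjunct for each. Weak Cooper elimination makes the slack a guarded variable:
\[
\exists z\in[0,4]:\ 5\mid p+z\ \wedge\ p+z\le 5q .
\]
The weight of the result does not depend on the number of cases. We want to express \textsc{Clique} in this style with weight $O(\log k)$, and then pass to coins. The first obstacle is that the Frobenius number also depends on amounts that have no meaning in the encoding.

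\begin{example}\label{ex:gaps}
For each $s\in[0,1]$, the equation $x_1+x_2=1$ has a solution in $\N^2$ with $x_1=s$. We can encode this by the coins $15$ and $13$, since a solution pays the amount $13+2s$. But $g(13,15)=167$, which tells us nothing about the equation. After adding the coins $4$, $6$, and $17$, the Frobenius number is $11$. For the equation $x_1+2x_2=1$, which has no solution with $x_1=0$, we use $26$ in place of $13$. The Frobenius number is then $13$, exactly the amount that encodes the failure.
\end{example}

Three such extra coins always suffice (Lemma~\ref{lem:coins}). The second obstacle is the number of cases in which a proposed clique can be wrong.

\begin{example}\label{ex:digits}
Let the base-$V$ digits of $z$ list $k$ vertices. Selecting one of them is a disjunction of $k$ cases. One $0/1$ variable per case gives weight at least $k$, so the resulting lower bound on the degree would be at most linear in the number of coins.
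\end{example}

The remedy is to halve the digit string repeatedly, with one guarded choice per step (Lemma~\ref{lem:digit}). The third obstacle is that the weight must not depend on the graph at all, so we cannot spend a constraint on each edge.

\begin{example}\label{ex:records}
The residues of $11p$ modulo $49$ for $p=1,2,\ldots$ are $11$, $22$, $33$, $44$, $6$, $17$, $28$, $39$, $1,\ldots$. For $p<49$, a new minimum occurs exactly at $p=1,5,9$. Modulo $7$ these positions are $1,5,2$. Apart from the initial position $1$, the two constants $11$ and $49$ thus store the set $\{2,5\}$. To prove that $p$ is not such a position, it suffices to exhibit one earlier position with a smaller residue.
\end{example}

Every set of small numbers can be stored in this way (Lemma~\ref{lem:table}).

\section{From Guarded Problems to Coins}\label{sec:coins}

We translate a guarded problem into coins in three steps. The first step introduces guarded slacks and quotients, so that only equations remain.

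\begin{lemma}\label{lem:slack}
From a guarded problem $C$ of weight $N$ one can compute in polynomial time a guarded problem $C'$ with at most $N$ variables such that $C\equiv\exists z:C'$, where $z$ lists the new variables. Apart from guards, $C'$ contains only equations.
\end{lemma}
\begin{proof}
Compute an integer $U$ that bounds $|p|$, within the guards, for all polynomials $p$ in $C$. Replace each inequality $p\le0$ by $p+z=0$ with a new $z\in[0,U]$. Replace each constraint $d\mid p$ by $p+dU=dz$ with a new $z\in[0,2U]$. \qed
\end{proof}

The second step merges all equations and guards into one equation.

\begin{lemma}\label{lem:agg}
Let $C$ consist of equations and guards $0\le x_j\le u_j$ for $j\in[1,N]$, where some $u_j$ is positive. One can compute in polynomial time positive integers $w_1,\ldots,w_{2N},b$ such that $(x_1,\ldots,x_N)\in\N^N$ satisfies $C$ if and only if it extends to some $x\in\N^{2N}$ with $w\cdot x=b$.
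\end{lemma}
\begin{proof}
Replace the upper guards by the equations $x_j+x_{N+j}-u_j=0$. Let $e_1(x)=0,\ldots,e_r(x)=0$ be all the equations, and let $\gamma\ge1$ bound the absolute values of their coefficients and constants. Write $|x|=\sum_{j\le 2N}x_j$ and $U=\sum_{j\le N} u_j$. Put $R=\gamma(U+1)+1$ and
\[
F(x)=\sum_{i=1}^r R^{i-1}e_i(x)=\sum_{j=1}^{2N}\varphi_jx_j-\psi .
\]
Let $\Phi$ be the maximum of $1$, $|\psi|$, and all $|\varphi_j|$. Put
\[
H=\Phi(U+2)+1,\qquad w_j=H+\varphi_j,\qquad b=HU+\psi .
\]
These numbers are positive and have polynomial length. Moreover, $w\cdot x-b=H(|x|-U)+F(x)$. A solution of all the equations has $|x|=U$ and $F(x)=0$, so it satisfies $w\cdot x=b$.

Conversely, let $x\in\N^{2N}$ satisfy $w\cdot x=b$. If $|x|\ge U+1$, then $w\cdot x\ge(H-\Phi)(U+1)=HU+\Phi+1>b$. If $|x|\le U-1$, then $w\cdot x\le(H+\Phi)(U-1)=HU-3\Phi-1<b$. Hence $|x|=U$. It follows that $F(x)=0$ and $|e_i(x)|<R$ for all $i$. Reducing $F(x)$ modulo $R$ gives $e_1(x)=0$. Dividing by $R$ and repeating gives $e_i(x)=0$ for all $i$. \qed
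\end{proof}

The third step generalizes Example~\ref{ex:gaps}. The three extra coins pay all irrelevant amounts, but they cannot take part in paying a relevant one.

\begin{lemma}\label{lem:coins}
Let $w_1,\ldots,w_r,b,m$ be positive integers. Put $P=b+1$, $q=mP$, $X=(b+m)q+1$, and
\[
a=(q,\ q+P,\ q+X,\ w_1X+P,\ w_2X,\ \ldots,\ w_rX).
\]
Then $a$ is a coin system. We have $g(a)<bX$ if and only if for every $s\in[0,m-1]$ there is an $x\in\N^r$ with $w\cdot x=b$ and $x_1=s$.
\end{lemma}
\begin{proof}
Since $X\equiv1\pmod q$, the coins $q$ and $q+X$ are coprime.

Assume that a suitable $x$ exists for every $s$, and let $t\ge bX$. Write $t\bmod q=\rho+Ps$ with $\rho\in[0,b]$ and $s\in[0,m-1]$. Since $q$ is a coin, it suffices to find a representable $t_0\le t$ with $t_0\equiv t\pmod q$.
\begin{itemize}
\item If $\rho<b$, take $t_0=\rho(q+X)+s(q+P)$. Then $t_0\equiv\rho+Ps\pmod q$ and $t_0<(b-1)X+(b+m-1)q<bX$.
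\item If $\rho=b$, take $t_0=bX+Ps$. The solution $x$ for $s$ represents $t_0$ by the last $r$ coins. The number $t-bX$ is nonnegative and congruent to $Ps$ modulo $q$, and $0\le Ps<q$. Hence $t\ge t_0$.
\end{itemize}

Assume now that $g(a)<bX$, and let $s\in[0,m-1]$. Then $bX+Ps$ has a representation with multiplicities $y_1,y_2,y_3,x_1,\ldots,x_r$, that is,
\[
bX+Ps=X(w\cdot x+y_3)+q(y_1+y_2+y_3)+P(x_1+y_2).
\]
Since $Ps<q<X$, we have $w\cdot x+y_3\le b$. Reduction modulo $P$ gives $w\cdot x+y_3\equiv b\pmod{b+1}$, so $w\cdot x+y_3=b$. What remains is $Ps=q(y_1+y_2+y_3)+P(x_1+y_2)$. Since $Ps<q$, all $y_i$ vanish. Therefore $x_1=s$ and $w\cdot x=b$. \qed
\end{proof}

Together, the three steps show that coins simulate guarded $\forall\exists$ sentences with linear overhead in the weight.

\begin{theorem}\label{thm:coins}
Let $C(s,x)$ be a guarded problem of weight $N$ in which $s$ has the guards $0\le s\le m-1$, where $m\ge2$. One can compute in polynomial time a coin system $a$ with at most $2N+3$ coins and an integer $\tau$ such that
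\[
g(a)<\tau\quad\Longleftrightarrow\quad\forall s\in[0,m-1]\ \exists x: C(s,x).
\]
\end{theorem}
\begin{proof}
Apply Lemmas~\ref{lem:slack}, \ref{lem:agg}, and~\ref{lem:coins}, with $s$ as the first variable. \qed
\end{proof}

\section{Guarded Case Distinctions}\label{sec:cases}

We now construct the guarded problems announced in Examples~\ref{ex:digits} and~\ref{ex:records}. A problem is called satisfiable for given values of its displayed variables if these values extend to a solution. For a disjunction with few cases, we use the standard encoding from integer programming.

\begin{lemma}\label{lem:or}
Let $C_0$ be a guarded problem, and let $C_1,\ldots,C_r$ be conjunctions of inequalities over its variables. One can compute in polynomial time a guarded problem $C$ with $C_0\wedge(C_1\vee\dots\vee C_r)\equiv\exists\varepsilon:C$. Its weight exceeds that of $C_0$ by $r$ plus the number of inequalities in $C_1,\ldots,C_r$.
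\end{lemma}
\begin{proof}
Add variables $\varepsilon_1,\ldots,\varepsilon_r\in[0,1]$ with sum $1$. For each inequality $p\le0$ in $C_i$, add $p\le U(1-\varepsilon_i)$, where $U$ bounds $|p|$ within the guards. \qed
\end{proof}

A choice among $2^\ell$ digits needs only $\ell$ binary choices.

\begin{lemma}\label{lem:digit}
For $B\ge2$ and $\ell\ge1$ there is a guarded problem $\Digit_{B,\ell}(z,i,y)$ of weight $8\ell+2$, computable in time polynomial in $2^\ell$ and $\log B$, with the following property. For $z\in[0,B^{2^\ell}-1]$ and $i\in[0,2^\ell-1]$, it is satisfiable if and only if $y=\lfloor z/B^i\rfloor\bmod B$.
\end{lemma}
\begin{proof}
Give $z$ and $i$ the stated guards, and write $z_\ell=z$ and $z_0=y$. For $j\in[1,\ell]$ put $Q_j=B^{2^{j-1}}$. Use variables $l_j,u_j,z_{j-1}\in[0,Q_j-1]$ and $\varepsilon_j\in[0,1]$ with
\[
z_j=l_j+Q_ju_j,\qquad |z_{j-1}-l_j|\le Q_j\varepsilon_j,\qquad |z_{j-1}-u_j|\le Q_j(1-\varepsilon_j).
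\]
These are four variables and four inequalities for each $j$. Finally, add the equation $i=\sum_j2^{j-1}\varepsilon_j$.

The $\varepsilon_j$ are the bits of $i$, and $l_j$ and $u_j$ are the lower and upper halves of the digit string $z_j$. Within the guards, the inequalities say precisely that $z_{j-1}=l_j$ if $\varepsilon_j=0$, and $z_{j-1}=u_j$ otherwise. By descending induction, $z_j$ consists of the $2^j$ digits of $z$ that start at position $\sum_{j'>j}2^{j'-1}\varepsilon_{j'}$. The case $j=0$ is the claim. \qed
\end{proof}

Next we store a table in two constants. The construction is a variant of the one by Nguyen and Pak~\cite{NP17b} and uses Hirzebruch--Jung continued fractions.

\begin{definition}
Let $D\ge2$ and $u$ be integers. A number $p\in[1,D-1]$ is a \emph{record} of $(D,u)$ if there is no $p'\in[1,p-1]$ with $(up'\bmod D)\le(up\bmod D)$.
\end{definition}

\begin{lemma}\label{lem:table}
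Let $M$ be a prime and $T\subseteq[2,M-1]$. One can compute, in time polynomial in $M$, a pair $(D,u)$ such that
\[
T=\{p\bmod M: p\text{ is a record of }(D,u),\ p\ge2\}.
\]
\end{lemma}
\begin{proof}
Let $t_2,\ldots,t_J$ list $T$, where $J=|T|+1$, and put $t_0=t_{J+1}=0$ and $t_1=1$. For $i\in[1,J]$, the number $t_i$ is invertible modulo $M$. So there is a $c_i\in[2,M+1]$ with $c_it_i\equiv t_{i-1}+t_{i+1}\pmod M$. For $i\in[1,J]$ define
\begin{align*}
p_0&=0,& p_1&=1,& p_{i+1}&=c_ip_i-p_{i-1},\\
r_{J+1}&=0,& r_J&=1,& r_{i-1}&=c_ir_i-r_{i+1}.
\end{align*}
By induction, $p_i\equiv t_i\pmod M$. Since $c_i\ge2$, the $p_i$ strictly increase and the $r_i$ strictly decrease. All of them are at most $(M+1)^J$.

The vectors $v_i=(p_i,r_i)$ satisfy $v_{i+1}=c_iv_i-v_{i-1}$. Hence $p_{i+1}r_i-p_ir_{i+1}$ does not depend on $i$, and the cases $i=0$ and $i=J$ give $r_0=p_{J+1}$. Let $D$ be this number and let $u=r_1$. It remains to show that the records are exactly $p_1,\ldots,p_J$.

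The lattice $\Gamma=\{(p,r)\in\Z^2: r\equiv up\pmod D\}$ has the basis $v_0=(0,D)$, $v_1=(1,u)$. By the recurrence, every pair $v_i,v_{i+1}$ is a basis of $\Gamma$. The cones spanned by these pairs cover the nonnegative quadrant, because the $v_i$ turn from $(0,D)$ to $(D,0)$. Thus every nonzero $v\in\Gamma\cap\N^2$ is a nonnegative integer combination of such a pair. In particular, $v\ge v_i$ for some $i$.

Let $p\in[1,D-1]$ and $v=(p,up\bmod D)$. Choose $i$ with $v\ge v_i$. Both coordinates of $v$ are below $D$, so $i\in[1,J]$ and $r_i=up_i\bmod D$. If $p\ne p_i$, then $p'=p_i$ shows that $p$ is not a record. If $p=p_i$, then $v=v_i$. A witness $p'$ against $p$ would then give some $v_j\le v_i$ with $p_j<p_i$. This is impossible, because $p_j<p_i$ implies $r_j>r_i$. \qed
\end{proof}

We apply this to the edge set of a graph. The number $p$ serves as a certificate for an edge, and a solution of the following problem refutes the certificate.

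\begin{lemma}\label{lem:test}
From a graph on the vertices $[0,V-1]$ one can compute in polynomial time a number $D\ge2$ and a guarded problem $\Test(\alpha,\beta,p)$ of constant weight with the following property. Two vertices $\alpha,\beta$ are adjacent if and only if there is a $p\in[0,D-1]$ for which $\Test(\alpha,\beta,p)$ is unsatisfiable.
\end{lemma}
\begin{proof}
Find a prime $M$ with $V^2+1<M\le2V^2+2$ by trial division. Apply Lemma~\ref{lem:table} to the set $T$ of all numbers $2+\alpha+V\beta$ with $\alpha,\beta$ adjacent. Take variables $\alpha,\beta\in[0,V-1]$, $p,r,p',r'\in[0,D-1]$, and $y\in[0,M-1]$, with the constraints
\[
D\mid up-r,\qquad D\mid up'-r',\qquad M\mid p-y .
\]
Using Lemma~\ref{lem:or}, add the disjunction
\[
(1\le p'\le p-1\wedge r'\le r)\ \vee\ y\le1+\alpha+V\beta\ \vee\ y\ge3+\alpha+V\beta .
\]
The divisibility constraints only determine $r$, $r'$, and $y$ as remainders. So the problem is unsatisfiable for $(\alpha,\beta,p)$ if and only if $p\bmod M=2+\alpha+V\beta$ and $p$ is a record. The first condition implies $p\ge2$. By Lemma~\ref{lem:table}, such a $p$ exists if and only if $2+\alpha+V\beta\in T$. This holds exactly for adjacent $\alpha,\beta$. \qed
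\end{proof}

\section{Parametric Branching Revisited}\label{sec:branch}

We turn to the algorithm. Fix a coin system $a$ with $n$ coins and length $L$, and put $A=(\max_ia_i)^2$. Every residue class modulo $a_1$ contains a sum of fewer than $a_1$ coins, so $g(a)<A$. Throughout this section, $\Lambda$ is a sublattice of $\Lambda_0=\{x\in\Z^n:a\cdot x=0\}$, given by a basis. Its rank is $d$, and its real span is $\R\Lambda$.

\begin{definition}
A vector $h\in\Z^n$ is a \emph{hole} of $\Lambda$ if $(h+\Lambda)\cap\N^n=\emptyset$. A \emph{shape} is a vector $\sigma$ whose $n$ entries are powers of two between $1/2$ and $2A$. The \emph{body} of $\sigma$ is $K=\{v\in\R\Lambda: v\ge-\sigma\}$.
\end{definition}

The integer $a\cdot h$ is not representable if and only if $h$ is a hole of $\Lambda_0$. There are at most $(2L+3)^n$ shapes. The body $K$ is compact because $a$ is positive, and it contains all $v\in\R\Lambda$ with $\|v\|_\infty\le1/2$. Its \emph{covering radius} $\mu$ is the least $\rho$ with $\rho K+\Lambda=\R\Lambda$.

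We say \emph{FPT time} for $f(n)$ times a polynomial of absolute degree in the length of the data at hand. We use three known results.
\begin{enumerate}
\item[(R1)] An integer linear program with at most $f(n)$ variables can be solved in FPT time~\cite{Len83,Kan87}. The same holds for mixed programs with at most $f(n)$ variables and constraints and with an objective in the integer variables, since Fourier--Motzkin elimination removes the real variables.
\item[(R2)] There is an absolute constant $c_0\ge1$ with the following property~\cite{RR23}. Let $K$ be a convex body in a space of dimension $d$, with covering radius $\mu$ for a lattice $\Lambda$ of full rank. Then there are $e\in[1,d]$ and a linear map $\pi$ onto $\R^e$ with $\pi(\Lambda)=\Z^e$ and $\vol(\pi(\mu K))\le(c_0\log^3(2d))^e$.
\item[(R3)] Every convex body $K\subseteq\R^e$ satisfies $\vol(K-K)\le4^e\vol(K)$~\cite{RS57}.
\end{enumerate}
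We take $c_0$ to be an integer and put $\kappa=32c_0\lceil\log(2n)\rceil^3$.

In weak Cooper elimination, a variable is placed at its lower bound plus one of boundedly many offsets. The next lemma provides such offsets for $e$ dimensions at once. They depend only on the lattice and the shape.

\begin{lemma}\label{lem:rule}
Let $d\ge1$, and let $K$ be the body of a shape. There is a procedure that runs in FPT time and either fails or returns a number $\nu\ge2$, a sublattice $\Lambda'\subseteq\Lambda$ of rank $d-e$ with $e\ge1$, and a set $\Delta\subseteq\Lambda$ of at most $\kappa^e$ vectors such that
\[
\text{(i) }\ \nu K+\Lambda=\R\Lambda,\qquad\quad\text{(ii) }\ \Lambda\cap\nu(K-K)\subseteq\Delta+\Lambda' .
\]
The procedure does not fail if $\mu>1$.
\end{lemma}
\begin{proof}
First we compute $\nu$, using an argument of Guruswami, Micciancio, and Regev~\cite{GMR05}. Let $\nu\ge2$ be the least power of two with $\frac12\Lambda\subseteq\frac\nu2K+\Lambda$. Each candidate is tested by $2^d$ integer programs, one for each coset of $\Lambda$ in $\frac12\Lambda$. Only polynomially many candidates are tried, because $K$ contains all vectors of $\R\Lambda$ of maximum norm at most $1/2$. Scaling and iterating the inclusion gives
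\[
2^{-j}\Lambda\subseteq\Big(\frac\nu2+\frac\nu4+\dots+\frac\nu{2^j}\Big)K+\Lambda\subseteq\nu K+\Lambda
\]
for all $j\ge1$. The right side is closed, and the union of the left sides is dense in $\R\Lambda$. This proves~(i). If $\nu>2$, minimality gives $\mu>\nu/4$. Hence $\mu>1$ implies $\nu\le4\mu$ in every case.

Next, put $S=\nu(K-K)$. The translates $\nu K+\lambda$ with $\lambda\in\Lambda$ form a locally finite closed cover of a connected space. So any two of them are joined by a chain of intersecting translates, and therefore $\Lambda\cap S$ generates $\Lambda$. We compute linearly independent $v_1,\ldots,v_d\in\Lambda\cap S$ one at a time. In each step we take integer linear forms that define the span found so far, and use (R1) to find a vector of $\Lambda\cap S$ on which one of the forms is at least $1$. This succeeds because $S$ is symmetric.

Finally, we try every proper subspace $W\subset\R\Lambda$, including $\{0\}$, that is spanned by vectors $\sum_i\gamma_iv_i$ with integers $|\gamma_i|\le n!\,\kappa^n$. There are at most $f(n)$ such subspaces. Let $e$ be the codimension of $W$. Using the Hermite normal form, compute $\Lambda'=\Lambda\cap W$ and a linear map $\pi_W$ on $\R\Lambda$ with kernel $W$ and $\pi_W(\Lambda)=\Z^e$. Using (R1), list the set $\pi_W(\Lambda\cap S)$ in lexicographic order, with one preimage in $\Lambda\cap S$ for each element. Discard $W$ as soon as more than $\kappa^e$ elements appear. If some $W$ is not discarded, return its preimages as $\Delta$. Then (ii) holds. Otherwise fail.

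It remains to show that some $W$ survives if $\mu>1$. Take $\pi$ and $e$ from (R2), and put $Z=\pi(S)$. By (R3) and $\nu\le4\mu$,
\[
\vol(Z)\le\big(16c_0\log^3(2n)\big)^e\le(\kappa/2)^e .
\]
By (i), the integer translates of $Z\supseteq\pi(\nu K)$ cover $\R^e$. So $Z$ contains a measurable fundamental domain of $\Z^e$. Its translates by the points of $Z\cap\Z^e$ are disjoint, have volume $1$, and lie in $2Z$. Hence $|Z\cap\Z^e|\le2^e\vol(Z)\le\kappa^e$.

The integer matrix with columns $\pi(v_1),\ldots,\pi(v_d)$ has rank $e$. Any $e$ of its columns form, together with $0$, a simplex in $Z$. So its $e\times e$ minors have absolute value at most $e!\vol(Z)\le n!\,\kappa^n$. By Cramer's rule, its kernel is spanned by integer vectors whose entries obey the same bound. Thus $W=\ker\pi$ is among the subspaces tried, and it is not discarded. \qed
\end{proof}

Being a hole is a universal statement. We now replace it by a list of existential conjunctions. A \emph{system} $\phi(h)$ is a conjunction of linear constraints in the integer vector $h$ and further integer and real variables. It \emph{accepts} $h$ if the further variables can be chosen to satisfy it. Put $Y=(2L+3)^n+2^n$.

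\begin{lemma}\label{lem:holes}
One can compute a family $\mathcal F(\Lambda)$ of at most $Y^{(2\kappa)^d}$ systems, each with at most $f(n)$ variables and constraints, with the following property. A vector $h\in\Z^n$ with $a\cdot h\le A$ is a hole of $\Lambda$ if and only if some system in $\mathcal F(\Lambda)$ accepts it.
\end{lemma}
\begin{proof}
We use induction on $d$. The family contains two kinds of systems.

The first kind covers the case that $h+\R\Lambda$ contains no nonnegative real vector. By Farkas' lemma, this holds if and only if $y\cdot h<0$ for an extreme ray $y$ of the cone $\{y\ge0: y\perp\Lambda\}$. Each extreme ray is determined by its support, so there are at most $2^n$ of them. For each we compute an integer generator $y$ and include the system $y\cdot h\le-1$. For $d=0$, these systems describe all holes.

For $d\ge1$, we run Lemma~\ref{lem:rule} on every shape $\sigma$. Whenever it returns $(\nu,\Lambda',\Delta)$, we include the system
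\begin{equation}\label{eq:sys}
c\in h+\R\Lambda,\quad c\le2\sigma,\quad x\in h+\Lambda,\quad x\ge c-\nu\sigma,\quad\bigwedge_{\delta\in\Delta}\phi_\delta(x+\delta)
\end{equation}
for every choice of systems $\phi_\delta\in\mathcal F(\Lambda')$, $\delta\in\Delta$. Here $c$ is real, the anchor $x$ is integer, and the $\phi_\delta$ receive disjoint sets of further variables. The two membership conditions are written with the basis of $\Lambda$. Since $a\cdot(x+\delta)=a\cdot h\le A$, the induction hypothesis applies to each $x+\delta$.

Suppose that (\ref{eq:sys}) accepts $h$, and that $x'\in(h+\Lambda)\cap\N^n$. Then $x'-c\ge-2\sigma$, so $x'-c\in2K\subseteq\nu K$. Also $x-c\in\nu K$. Hence $x'-x\in\Lambda\cap\nu(K-K)$. By (ii), $x'\in x+\delta+\Lambda'$ for some $\delta\in\Delta$. This contradicts the fact that $x+\delta$ is a hole of $\Lambda'$. Thus every accepted vector is a hole.

Conversely, let $h$ be a hole with $a\cdot h\le A$ that is not accepted by a system of the first kind. Choose a nonnegative $c\in h+\R\Lambda$. Since $a\cdot c\le A$, all entries of $c$ are at most $A$. So there is a shape $\sigma$ with
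\[
\sigma_i\le c_i+\tfrac12<2\sigma_i\qquad\text{for all }i.
\]
If its body had $\mu\le1$, then $h+\Lambda$ would contain a point of $c+K$. All entries of this point would be integers that are at least $-1/2$, so $h$ would not be a hole. Hence $\mu>1$, and the procedure does not fail on $\sigma$. By (i), there is an $x\in h+\Lambda$ with $x-c\in\nu K$. Each $x+\delta$ is a hole of $\Lambda'$, because $x+\delta+\Lambda'\subseteq h+\Lambda$. By induction it is accepted by some $\phi_\delta$, and the corresponding system (\ref{eq:sys}) accepts $h$.

Each shape contributes at most $Y^{(2\kappa)^{d-e}\kappa^e}\le Y^{(2\kappa)^d/2}$ systems. Therefore
\[
|\mathcal F(\Lambda)|\le2^n+(2L+3)^n\,Y^{(2\kappa)^d/2}\le Y^{1+(2\kappa)^d/2}\le Y^{(2\kappa)^d}.
\]
Each system is assembled along a tree of depth at most $n$ and degree at most $\kappa^n$, with $O(n)$ variables and constraints per node. So it has at most $f(n)$ of them in total. \qed
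\end{proof}

\section{Hardness and Running Time}\label{sec:main}

\subsection{Proof for Hardness}

We let one number $s$ encode $k$ vertices and a certificate for each pair of them. A guarded problem selects a pair and refutes its certificate. A clique then corresponds to a value of $s$ for which this problem has no solution.

\begin{lemma}\label{lem:clique}
From a graph with $V$ vertices and a number $k\in[2,V]$ one can compute, in time $V^{O(1)}$, a guarded problem $C(s,x)$ of weight $32\log k+O(1)$ with guards $0\le s\le m-1$, where $m\ge2^k$. The graph has a clique of size $k$ if and only if $C(s,x)$ is unsatisfiable for some $s\in[0,m-1]$.
\end{lemma}
\begin{proof}
Let the vertex set be $[0,V-1]$, and take $D$ and $\Test$ from Lemma~\ref{lem:test}. Put $\ell=\lceil\log k\rceil$, $m_1=V^{2^\ell}$, $m_2=D^{2^{2\ell}}$, and $m=m_1m_2$. We use variables $s\in[0,m-1]$, $s_1\in[0,m_1-1]$, $s_2\in[0,m_2-1]$, $i,j\in[0,k-1]$, and $o\in[0,2^{2\ell}-1]$. Let $C$ be the conjunction of
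\begin{gather*}
s=s_1+m_1s_2,\qquad i+1\le j,\qquad o=i+2^\ell j,\\
\Digit_{V,\ell}(s_1,i,\alpha),\qquad\Digit_{V,\ell}(s_1,j,\beta),\qquad\Digit_{D,2\ell}(s_2,o,p),\\
\Test(\alpha,\beta,p),
\end{gather*}
where the four subproblems have disjoint auxiliary variables. The weight is $8(\ell+\ell+2\ell)+O(1)$. Since $2^\ell<2V$ and $\log D=V^{O(1)}$, the construction takes time $V^{O(1)}$.

Fix $s$. Let $\alpha_0,\alpha_1,\ldots$ be the base-$V$ digits of $s_1$, and let $p_0,p_1,\ldots$ be the base-$D$ digits of $s_2$. By Lemma~\ref{lem:digit}, $C$ is unsatisfiable for $s$ if and only if $\Test(\alpha_i,\alpha_j,p_{i+2^\ell j})$ is unsatisfiable for all $0\le i<j<k$. In that case $\alpha_0,\ldots,\alpha_{k-1}$ are pairwise adjacent by Lemma~\ref{lem:test}, so they form a clique of size $k$.

Conversely, given such a clique, we use its vertices as the first $k$ digits of $s_1$. The positions $i+2^\ell j$ are distinct, so we can put a certificate from Lemma~\ref{lem:test} into each of these digits of $s_2$. For the resulting $s$, the problem $C$ is unsatisfiable. \qed
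\end{proof}

\begin{theorem}\label{thm:lower}
Consider \textsc{Frobenius} on instances with $n$ coins and length $L$.
\begin{enumerate}
\item It is W[1]-hard for the parameter $n$.
\item It is NP-hard under many-one reductions on instances with $n=O(\log L)$.
\item Unless ETH fails, it cannot be solved in time $f(n)\,L^{O(2^{n/65})}$ for any computable function $f$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:clique} and Theorem~\ref{thm:coins}, an instance of \textsc{Clique} is transformed in polynomial time into a pair $(a,\tau)$ with $n\le64\log k+O(1)$ coins. The graph has a clique of size $k$ if and only if $g(a)\ge\tau$. This proves the first claim. The coin $q$ is at least $m\ge2^k$, so $L\ge k$, and the second claim follows. Finally, $L=V^{O(1)}$ and $2^{n/65}=O(k^{64/65})$. An algorithm as in the third claim would solve \textsc{Clique} in time $f(k)V^{O(k^{64/65})}$, which contradicts ETH. \qed
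\end{proof}

\subsection{Proof for the Running Time}

Once the holes are described by conjunctions, the Frobenius number is the best optimum among finitely many integer programs.

\begin{theorem}\label{thm:upper}
There is a deterministic algorithm that computes the Frobenius number of $n$ coins of length $L$ in time $f(n)\,L^{(\log2n)^{O(n)}}$ for a computable function $f$.
\end{theorem}
\begin{proof}
Compute a basis of $\Lambda_0$ and the family $\mathcal F(\Lambda_0)$. For each system in the family, use (R1) to maximize $a\cdot h$ subject to the system and to $a\cdot h\le A$. Return the largest value found. Every integer has the form $a\cdot h$ with $h\in\Z^n$, and $g(a)<A$. So the result is $g(a)$ by Lemma~\ref{lem:holes}.

The recursion in Lemma~\ref{lem:holes} has depth less than $n$ and makes at most one recursive call per shape. It therefore visits $L^{O(n^2)}$ lattices. At each level, the length of the data is raised to at most a constant power and multiplied by $f(n)$. Hence all data have length at most $f(n)L^{2^{O(n)}}$. Each call of Lemma~\ref{lem:rule} and each final optimization takes time of the same form. Every family has at most $Y^{(2\kappa)^n}$ members, where $Y=L^{O(n)}$ and $\kappa=O(\log^3(2n))$. Multiplying these bounds proves the claim. \qed
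\end{proof}

The bounds carry over to the two problems that Kannan studied along with the Frobenius number.

\begin{corollary}
\begin{enumerate}
\item Sentences $\forall s\in[0,m-1]\,\exists x:C(s,x)$, where $C$ is a guarded problem of weight $N$ and length $L$ with guards $0\le s\le m-1$, can be decided in time $f(N)L^{(\log2N)^{O(N)}}$ if $m\ge2$. Under ETH, they cannot be decided in time $f(N)L^{O(2^{N/33})}$.
\item Under ETH, the covering radius of a rational simplex with respect to a rational lattice in dimension $d$ cannot be computed in time $f(d)L^{O(2^{d/65})}$, where $L$ is the input length.
\end{enumerate}
\end{corollary}
\begin{proof}
The upper bound in the first claim follows from Theorems~\ref{thm:coins} and~\ref{thm:upper}. The lower bound follows from Lemma~\ref{lem:clique}, since there $2^{N/33}=O(k^{32/33})$. For the second claim we use Kannan's identity~\cite{Kan92}. It states that $g(a)+a_1+\dots+a_n$ is the covering radius of the simplex $\{x\in\R^{n-1}: x\ge0,\ \sum_{i<n}a_ix_i\le1\}$ with respect to the lattice $\{x\in\Z^{n-1}: a_n\mid\sum_{i<n}a_ix_i\}$. Now apply Theorem~\ref{thm:lower}. \qed
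\end{proof}

\section{Conclusion and Future Work}

We set out to decide whether the Frobenius number is as easy, for few coins, as the representability of a single amount. Unless $\mathrm{FPT}=\mathrm{W}[1]$, it is not. Under ETH, the best possible degree lies between $2^{\Omega(n)}$ and $2^{O(n\log\log n)}$. The reason for the lower bound is that guarded variables compress case distinctions exponentially, and that coins simulate guarded variables at constant cost.

We have not closed the gap of $\log\log n$ in the second exponent. It comes from the logarithmic factor in (R2), which cannot be replaced by a constant for general convex bodies~\cite{KL88}. Reaching degree $2^{O(n)}$ would therefore seem to require a branching rule that is not based on volume alone. We have also made no attempt to optimize the constant $65$ or the function $f$ in Theorem~\ref{thm:upper}.

\end{document}
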